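\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}

\title{Replication in Higher Rank and the Fake Monster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
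\maketitle

\begin{abstract}
Replicability of a $q$-series says that an infinite product over a lattice of signature $(1,1)$ has factors which depend only on norms, and an expansion supported on isotropic vectors. We impose these conditions on products over Lorentzian lattices of rank $n\geq 3$, and prove that they force the product to be a holomorphic modular form of singular weight on $\Or(2,n)$. We then show that a Lorentzian generalized Kac--Moody algebra of rank at least $3$ with a Weyl vector, whose root multiplicities depend only on the norm and a congruence class, has an automorphic denominator function. Its rank is therefore at most $20$, unless it is the fake monster Lie algebra.
\end{abstract}

\section{Introduction}

Borcherds' proof \cite{B92} of the moonshine conjectures of Conway and Norton \cite{CN} passes through a Lie algebra with two unusual properties. It has a Weyl vector, and the multiplicity of a root depends only on its norm. The same properties, up to congruence conditions, are shared by the fake monster Lie algebra and its relatives, and the denominator functions of these algebras are automorphic forms. The purpose of this paper is to prove that in rank at least three the two properties \emph{imply} automorphy.

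It is best to begin with rank two. Given a formal series $f(q)=q^{-1}+a_1q+a_2q^2+\cdots$, define numbers $h_{m,k}$ by
\begin{gather}\label{ranktwo}
f(p)-f(q)=p^{-1}\big(1-pq^{-1}\big)\exp\bigg(-\sum_{m,k\geq 1}h_{m,k}p^mq^k\bigg).
\end{gather}
The series is replicable, in the sense of Norton \cite{Nor}, if $h_{m,k}$ depends only on $mk$ and $\gcd(m,k)$. Regard $(m,k)$ as a vector of norm $2mk$. Then the left side of \eqref{ranktwo} involves only isotropic vectors, while the coefficients on the right depend only on norm and divisibility. Norton conjectured that the tension between the two sides makes $f$ a Hauptmodul, apart from the series $q^{-1}+a_1q$. Under further hypotheses, such as complete replicability or finite order, modularity was obtained by Martin \cite{Mar}, Kozlov \cite{Koz}, Cummins and Gannon \cite{CG} and Carnahan \cite{Car}; see \cite{CS,SS} for recent work.

Cummins and Matias \cite{CM} studied the baby monster Lie algebra, whose multiplicities depend on the norm and on the root modulo $2$. They interpreted its denominator identities as a form of replication governed by the Hecke operators of $\Gamma_0(2)^+$. They asked whether such identities imply modularity by themselves, and suggested that replication should be tied to the Hecke algebras of other groups.

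Identities like \eqref{ranktwo} also exist in higher rank. The first was the denominator identity of the fake monster Lie algebra \cite{B90},
\begin{gather}\label{fake}
\sum_{w\in W}\det(w)\,w\bigg(e^\rho\prod_{k\geq1}\big(1-e^{k\rho}\big)^{24}\bigg)=e^\rho\prod_{\alpha>0}\big(1-e^\alpha\big)^{p_{24}(1+\alpha^2/2)},
\end{gather}
which lives on the even unimodular lattice $II_{1,25}$. Here $\rho$ is isotropic and $p_{24}$ counts partitions into parts of $24$ colours. This function is an automorphic form $\Phi_{12}$ on $\Or(2,26)$ \cite{B95}. For \eqref{fake} and its known relatives, the exponents are first recognized as coefficients of a modular form, and automorphy is then deduced, usually from Borcherds' lift \cite{B98}.

The classification theory takes automorphy as its starting point. Gritsenko and Nikulin \cite{GN} make it part of the definition of a Lorentzian Kac--Moody algebra. It is also a hypothesis in Scheithauer's classification \cite{Sch}, in the rank bound of Wang and Williams \cite{WW}, and in the recent classification and finiteness results of Sun, Wang and Williams \cite{SWW} and of Li and Wang \cite{LW}. We know of no earlier theorem in rank $n\geq3$ which derives automorphy without a modular input.

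Here we ask Norton's question in rank $n\geq 3$, where the relevant Hecke correspondences are those of the orthogonal group of the lattice. In Section~\ref{sec:rep} we define replicable products. They are formal series with complex coefficients, and their factors in timelike directions are arbitrary power series, subject only to depending on a norm and a congruence class. We prove that they converge on a tube domain. In Section~\ref{sec:hecke} we show that their zeros lie on hyperplanes and on quadrics with rational centres. In Section~\ref{sec:aut} we prove that \emph{every nontrivial replicable product supported on isotropic vectors is a holomorphic modular form of singular weight $n/2-1$} (Theorem~\ref{automorphy}). There is no analogue of the exceptional series $q^{-1}+a_1q$.

Section~\ref{sec:lie} contains the application to Lie algebras (Theorem~\ref{main}). \emph{If a Lorentzian generalized Kac--Moody algebra of rank $n\geq3$ has a Weyl vector $\rho$, and its multiplicities depend only on the norm and a congruence class, then $\rho^2=0$ and its denominator function is a modular form of singular weight.} With the theorem of Wang and Williams it follows that $n\leq20$, or else $n=26$ and the algebra is the fake monster. The critical dimension $26$ is thus forced by conditions on roots alone.

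Some of the ideas have precedents. Heim and Murase \cite{HM} applied Hecke symmetries to the divisor of a function already known to be modular, in order to characterize Borcherds products. The reflection principle of Section~\ref{sec:aut} was used by Wang and Williams \cite{WW} for modular forms of singular weight. The overall plan, which is to convert coincidences of values into global symmetries, is that of Cummins and Gannon \cite{CG}. The main new step is Proposition~\ref{zeros}, which determines the shape of the zeros before any modularity is known.

\section{Replication on Lorentzian lattices}\label{sec:rep}

For background we refer to \cite{B88,Kac} on generalized Kac--Moody algebras and to \cite{B98} on automorphic products.

Throughout, $M$ is a lattice of rank $n\geq3$ with a rational valued symmetric bilinear form of signature $(1,n-1)$. This is the negative of the usual form on a root lattice, so real roots will have negative norm. We put $V=M\otimes\R$ and $V_\Q=M\otimes\Q$, and write $M^\vee$ for the dual lattice. A nonzero vector $\lambda$ is \emph{timelike}, \emph{isotropic} or \emph{spacelike} as its norm $\lambda^2=(\lambda,\lambda)$ is positive, zero or negative. Let $C$ be one of the two cones of timelike vectors and let $T=V+iC$. We write $\ee(x)=\exp(2\pi ix)$. The symbol $e^\lambda$ denotes both a formal exponential and the function $\ee((\lambda,z))$ on $T$.

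For $y\in C$ the form $2(\lambda,y)^2/y^2-\lambda^2$ is positive definite. So if $\lambda^2\geq-B$, the Euclidean length of $\lambda$ is $O(1+|(\lambda,y)|)$, locally uniformly in $y$. In particular the walls $\lambda^\perp$, for $\lambda\in M$ with $-B\leq\lambda^2<0$, are locally finite in $C$. Call $y\in C$ \emph{generic} if it is orthogonal to no nonzero vector of $M$. We fix a generic $y_0$ and call $\lambda$ \emph{positive} if $(\lambda,y_0)>0$.

Fix $N\geq1$, and let $\Gamma$ be the group of isometries of $M$ which lie in the identity component $\SO^+(V)$ and act trivially on $M/NM$. It is an arithmetic lattice in $\SO^+(V)$, and we use the following standard consequences. Every subgroup of finite index acts irreducibly on $V$. For $y\in C$, the rays through the points of $\Gamma y$ accumulate at every ray of $\partial C$. Finally, $\Gamma$ has finitely many orbits on the rational isotropic rays, and on the vectors of given positive norm in $D^{-1}M$, for any integer $D\geq1$.

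\subsection{Replicable products}

\begin{Definition}\label{def}
Let $\rho\in V$. For each primitive $\lambda\in M$ which is spacelike or lies in $\overline C$, let $R_\lambda\in1+X\C[[X]]$ be a formal power series. Suppose that:
\begin{enumerate}\itemsep=0pt
\item[(R1)] $R_\lambda$ depends only on $\lambda^2$ and on the class of $\lambda$ in $M/NM$.
\item[(R2)] For spacelike $\lambda$, $R_\lambda$ is a polynomial whose zeros are roots of unity, and the zeros of $R_{-\lambda}$ are their inverses, with the same multiplicities. There is a $B$ such that $R_\lambda=1$ if $\lambda^2<-B$.
\item[(R3)] For isotropic $\lambda$, $R_\lambda$ converges and has no zeros in the disc $|X|<1$.
\end{enumerate}
The formal product over the positive primitive vectors,
\begin{gather*}
\Phi=e^\rho\prod_{\lambda>0}R_\lambda\big(e^\lambda\big)=\sum_\mu a(\mu)e^\mu,
\end{gather*}
is called \emph{replicable} if in addition
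\begin{enumerate}
\item[(R4)] $a(\mu)\neq0$ only when $\mu^2=\rho^2$.
\end{enumerate}
It is \emph{nontrivial} if some $R_\lambda$ is different from $1$.
\end{Definition}

\begin{Remark}
In \eqref{ranktwo} we have $\rho=(-1,0)$. There (R1) with $N=1$ is Norton's condition, and (R4) says that the product is a function of $p$ plus a function of $q$. Conditions (R2) and (R3) take the place of the normalization of $f$. Condition (R3) is automatic if $R_\lambda$ is a product of factors $1-\zeta X^k$ with bounded exponents, where $\zeta$ runs over a finite set of roots of unity. Nothing is assumed about the growth or the rationality of the coefficients of the timelike factors.
\end{Remark}

\begin{Remark}
By the product formula \cite[Theorem~13.3]{B98}, the expansion of a holomorphic Borcherds product of singular weight at a zero-dimensional cusp is a constant multiple of a replicable product with $\rho^2=0$. We allow $\rho=0$, which occurs for the fake monster superalgebra.
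\end{Remark}

\subsection{Convergence}

In this subsection $\Phi$ is a nontrivial replicable product. Its \emph{support} is the set of $\mu$ with $a(\mu)\neq0$.

\begin{Lemma}\label{equiv}
The support of $\Phi$ lies in $\overline C\cap V_\Q$, and $|a(\gamma\mu)|=|a(\mu)|$ for all $\gamma\in\Gamma$.
\end{Lemma}

\begin{proof}
For generic $y\in C$ let $\Pi_y$ be the product of the $R_\lambda(e^\lambda)$ over the primitive $\lambda$ with $(\lambda,y)>0$. When $y$ is replaced by $y'$, only finitely many nontrivial factors change. By (R2), $R_{-\lambda}(e^{-\lambda})$ is $R_\lambda(e^\lambda)$ times an exponential and a constant of modulus one. Hence
\begin{gather}\label{wall}
\Pi_{y'}=u\,e^\nu\,\Pi_y,\qquad |u|=1,\quad\nu\in M,
\end{gather}
as formal sums. By (R1), $\gamma\Pi_{y_0}=\Pi_{\gamma y_0}$ for $\gamma\in\Gamma$. So $\gamma\Phi=ue^\nu\Phi$ for some $\nu\in V$ and $|u|=1$.

Both $\Phi$ and $\gamma\Phi$ satisfy (R4), so $2(\mu,\nu)+\nu^2=0$ on the support. Thus $\nu$ is orthogonal to all the differences $\mu-\rho$. These differences span $V$: their span contains the exponents of $\log\Pi_{y_0}$, hence all $\lambda$ with $R_\lambda\neq1$, and these form a nonempty $\Gamma$-stable set. Therefore $\nu=0$. The equations $2(\rho,\mu-\rho)=-(\mu-\rho)^2$, with $\mu-\rho\in M$, also show that $\rho\in V_\Q$.

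Finally, for $\mu$ in the support we have $(\mu,\gamma y_0)=(\gamma^{-1}\mu,y_0)\geq(\rho,y_0)$ for all $\gamma\in\Gamma$. Letting the ray through $\gamma y_0$ tend to the ray through $\xi\in\partial C$ gives $(\mu,\xi)\geq0$. Hence $\mu\in\overline C$.
\end{proof}

\begin{Lemma}\label{conv}
The series $\Phi$ converges absolutely and locally uniformly on $T$. Suppose that $\rho^2=0$ and that the support contains a positive multiple of the primitive vector $\delta\in M$. Then $R_\lambda=1$ for all spacelike $\lambda\perp\delta$, and the terms of $\Phi$ with exponent in $\R\delta$ have sum
\begin{gather}\label{phi}
u\,e^{s\delta}R_\delta\big(e^\delta\big),\qquad |u|=1,\quad s\geq0.
\end{gather}
\end{Lemma}

\begin{proof}
If $\rho^2>0$, the support is a finite union of $\Gamma$-orbits. The coefficients are then bounded, and convergence is clear.

Let $\rho^2=0$ and put $y=y_0+t\delta$. If $\lambda\perp y$ and $\lambda^2\geq-B$, the Cauchy--Schwarz inequality in $y^\perp$ gives $(\lambda,\delta)^2\leq B(\delta,y_0)^2/y^2$, which tends to $0$ as $t\to\infty$. So for large $t$ the point $y$ crosses no more walls with $(\lambda,\delta)\neq0$. Choose a large $t$ with $y$ generic. Then every nontrivial factor of $\Pi_y$ has $(\lambda,\delta)\geq0$.

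By \eqref{wall}, $\Phi=ue^{\rho'}\Pi_y$. The terms of $\Phi$ for which $(\mu,\delta)$ is least therefore have sum $ue^{\rho'}\prod R_\lambda(e^\lambda)$, the product being over the factors of $\Pi_y$ with $\lambda\perp\delta$. By Lemma~\ref{equiv} the least value is $0$, and it is attained only on $\R_{\geq0}\delta$. This proves the statements about $\delta$.

There are finitely many orbits of such $\delta$. So (R3) gives $|a(k\delta)|\leq c_\epsilon\exp(\epsilon k)$ for each $\epsilon>0$, uniformly in $\delta$. For $y$ in a compact subset of $C$ the numbers $(\delta,y)$ are bounded below by a positive constant, and hence $|a(\mu)|\leq c\exp(\pi(\mu,y))$. Convergence follows.
\end{proof}

Let $\Phi_0$ be $e^\rho$ times the product of the factors with $\lambda^2\leq0$. For primitive $\lambda\in C$ define $h(d\lambda)$ by $-\log R_\lambda(X)=\sum_{d\geq1}h(d\lambda)X^d$, and put
\begin{gather*}
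L=\sum_{\lambda\in M\cap C}h(\lambda)e^\lambda.
\end{gather*}

\begin{Lemma}\label{factor}
The product $\Phi_0$ converges on $T$, and its zeros lie on hyperplanes $(\lambda,z)=x$, where $x\in\Q$ and $\lambda$ is spacelike with $R_\lambda\neq1$. The function $\Psi=\Phi/\Phi_0$ is holomorphic on $T$. There is a $y_1\in C$ such that, for $\im z\in y_1+C$, the series $L$ converges absolutely and $\Psi=\exp(-L)$.
\end{Lemma}

\begin{proof}
For $\lambda^2\leq0$ we have $R_\lambda(X)=1+O(X)$ on $|X|\leq1/2$, uniformly in $\lambda$. For $y$ in a compact subset of $C$, all but finitely many of the positive $\lambda$ with $\lambda^2\geq-B$ have $(\lambda,y)$ greater than a fixed multiple of their Euclidean length. With (R2) and (R3) this gives the first statement.

If $y_1$ is a large multiple of $y_0$, the absolute values of the terms of $e^{-\rho}\Phi-1$ have sum less than $1$ near $iy_1$. So $\log(e^{-\rho}\Phi)$ converges absolutely there, and so does its subseries $-L$. Then $L$ converges absolutely for $\im z\in y_1+C$, and $\Psi=\exp(-L)$ on this set by analytic continuation.

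A pole of $\Psi$ would lie along a hyperplane $(\lambda,z)=x$ with $\lambda$ spacelike and $x$ real. But $\lambda^\perp$ meets $C$, so it meets $y_1+C$. Such a hyperplane therefore meets the region where $\Psi=\exp(-L)$, and there is no pole.
\end{proof}

\section{Hecke correspondences and zeros}\label{sec:hecke}

For $a\in V$ and $\kappa\in\C$ put
\begin{gather*}
Q(a,\kappa)=\big\{z\in T\mid(z-a)^2=\kappa\big\}.
\end{gather*}
Write $z-a=\beta y+x+iy$ with $\beta\in\R$ and $x\in y^\perp$. The equation becomes
\begin{gather*}
2\beta y^2=\im\kappa,\qquad y^2-\frac{(\im\kappa)^2}{4y^2}=x^2-\re\kappa .
\end{gather*}
The left side of the second equation is increasing in $y^2$. So $Q(a,\kappa)$ is empty if $\kappa\in[0,\infty)$. Otherwise it is parametrized by the ray through $y$ and the vector $x$, which ranges over $y^\perp$ or over a ball in $y^\perp$. It is then a smooth connected hypersurface.

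The result of this section does not use (R4).

\begin{Proposition}\label{zeros}
Let $h\colon M\cap C\to\C$ be such that $h(d\lambda)$, for $\lambda$ primitive, depends only on $d$, $\lambda^2$ and the class of $\lambda$ in $M/NM$. Suppose that $L=\sum h(\lambda)e^\lambda$ converges absolutely for $\im z\in y_1+C$, and that $\exp(-L)$ extends to a holomorphic function $\Psi$ on $T$. Then each irreducible component of the zero set of $\Psi$ is either
\begin{enumerate}\itemsep=0pt
\item[$1)$] a quadric $Q(a,\kappa)$ with $a\in V_\Q$, or
\item[$2)$] a hyperplane $(\lambda_0,z)=x$ with $\lambda_0\in M\cap C$.
\end{enumerate}
\end{Proposition}

We prepare for the proof with three lemmas. The word \emph{component} will mean an irreducible component of the zero set of $\Psi$. Fix a component $Y$, a point $z_0\in Y$, and a compact set $F\subset V$ with $F+M^\vee=V$. Let $E$ be the identity component of the closed subgroup $\{t\in V\mid Y+t=Y\}$, and put
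\begin{gather*}
\Sigma=\{t\in V\mid Y+t\ \text{is a component}\}.
\end{gather*}

\begin{Lemma}\label{transl}
The subspace $E$ is rational and negative definite, and $\Sigma$ is a finite union of cosets of $E+M^\vee$.
\end{Lemma}

\begin{proof}
The function $\Psi$ is periodic under $M^\vee$, so $\Sigma$ is a union of cosets of $E+M^\vee$. If $t\in\Sigma$ is confined to a compact set, so is the point $z_0+t$ of $Y+t$. Only finitely many components meet a compact set. So each bounded part of $\Sigma$ is covered by finitely many cosets of the stabilizer of $Y$, and hence by finitely many cosets of $E$. Applied to $\Sigma\cap F$, this gives the last statement. Applied to $E+M^\vee\subset\Sigma$, it shows that the image of $M^\vee$ in $V/E$ is discrete, which means that $E$ is rational.

If $E$ is not negative definite, it contains a nonzero $v\in\overline C$. The function $s\mapsto\Psi(z_0+sv)$ is holomorphic on the closed upper half-plane and vanishes for real $s$, so it vanishes identically. On the other hand $\Psi$ has an absolutely convergent Fourier series on $T$. Its coefficients can be computed from $\exp(-L)$, so it has the form $1+\sum_{\lambda\in M\cap C}b(\lambda)e^\lambda$. Hence $\Psi(z_0+isv)\to1$ as $s\to+\infty$, a contradiction.
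\end{proof}

By Lemma~\ref{transl} there are primitive vectors $\lambda_0\in M\cap C$ orthogonal to $E$. Take any one of them, and let $K\cong\SO(n-1)$ be its stabilizer in $\SO^+(V)$. The next lemma is where replication is used.

\begin{Lemma}\label{hecke}
For all $g$ in a dense subset of $K$ there is a $t\in V$ such that $gY+t$ is a component.
\end{Lemma}

\begin{proof}
Let $\mathcal P$ be the finite set of primes which divide $N$, or divide the order of a torsion element of the finite subset $\Sigma/(E+M^\vee)$ of the torus $V/(E+M^\vee)$. Write $M_p=M\otimes\Z_p$. We consider the rational $g\in K$ which, for every $p\in\mathcal P$, preserve $M_p$ and act trivially on $M_p/NM_p$. These are dense in $K$. Indeed they include the Cayley transforms $(1+\eta)(1-\eta)^{-1}$ of all rational $\eta\in\operatorname{Lie}K$ which are $p$-adically small for $p\in\mathcal P$.

Fix such a $g$. Let $\mathcal S$ be the finite set of primes with $gM_p\neq M_p$; it is disjoint from $\mathcal P$. Put
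\begin{gather*}
A=\big\{\lambda\in M\cap g^{-1}M\mid\lambda\notin pM\ \text{and}\ g\lambda\notin pM\ \text{for all}\ p\in\mathcal S\big\}.
\end{gather*}
Then $\lambda_0\in A$. Let $d\lambda\in A\cap C$ with $\lambda$ primitive. Then $d$ is prime to $\mathcal S$. Checking one prime at a time, we see that $g\lambda$ is a primitive vector of $M$ congruent to $\lambda$ modulo $NM$. Hence
\begin{gather}\label{hsym}
h(g\mu)=h(\mu)\qquad\text{for all}\ \mu\in A\cap C.
\end{gather}

Both $A$ and $gA$ are unions of cosets of $PM$, for some integer $P$ whose prime factors lie in $\mathcal S$. Put $J=P^{-1}M^\vee/M^\vee$. Write the characteristic functions of $A$ and $gA$ as $\sum_{t\in J}w(t)\ee((\lambda,t))$ and $\sum_{t\in J}w'(t)\ee((\lambda,t))$. Then \eqref{hsym} becomes
\begin{gather}\label{corr}
\sum_{t\in J}w(t)L(z+t)=\sum_{t\in J}w'(t)L(gz+t),
\end{gather}
valid on the nonempty open set where $\im z$ and $g\im z$ both lie in $y_1+C$.

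Since $dL=-d\Psi/\Psi$, the differential of \eqref{corr} is an identity between meromorphic $1$-forms on all of $T$. Let $m(Y')$ denote the order of $\Psi$ along a hypersurface $Y'$. Taking residues along $Y$ gives
\begin{gather}\label{res}
\sum_{t\in J}w(t)\,m(Y+t)=\sum_{t\in J}w'(t)\,m(gY+t).
\end{gather}

If $t\in J$ and $m(Y+t)\neq0$, the image of $t$ in $\Sigma/(E+M^\vee)$ has order dividing $P$. By the choice of $\mathcal P$ this image is zero. So the left side of \eqref{res} is $m(Y)\sum_{t\in J_0}w(t)$, where $J_0$ is the subgroup of those $t\in J$ which lie in $E+M^\vee$.

By the orthogonality of characters, $\sum_{t\in J_0}w(t)$ is the proportion of the annihilator of $J_0$ in $M/PM$ which lies in $A$. This proportion is positive, because $\lambda_0$ lies in both sets. Hence some $m(gY+t)$ is nonzero.
\end{proof}

\begin{Lemma}\label{allK}
For every $g\in K$ there is a $t\in V$ with $gY+t=Y$.
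\end{Lemma}

\begin{proof}
Let $Y_1,\dots,Y_k$ be the components which meet the compact set $Kz_0+F$. Let $K_j$ be the set of $g\in K$ such that $gY+t=Y_j$ for some $t\in F$. This set is closed. For if $g_iY+t_i=Y_j$ and $(g_i,t_i)\to(g,t)$, then $gY+t\subset Y_j$, and both sides are irreducible hypersurfaces.

In Lemma~\ref{hecke} we may take $t\in F$, so the union of the $K_j$ is dense, and is therefore $K$. It follows that some $K_j$ has nonempty interior. The elements $g$ with the stated property form a subgroup containing $K_j^{-1}K_j$. This subgroup is open, and $K$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zeros}]
By Lemma~\ref{allK}, $K$ preserves $E\subset\lambda_0^\perp$. Since $K$ acts irreducibly on $\lambda_0^\perp$, either $E=\lambda_0^\perp$ or $E=0$. In the first case the complex tangent spaces of $Y$ contain $\lambda_0^\perp\otimes\C$. So $(\lambda_0,z)$ is constant on $Y$, and we are in case~2).

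Suppose that $E=0$. Let $\mathcal G$ be the closed group of all maps $z\mapsto gz+t$, with $g\in\SO^+(V)$ and $t\in V$, which preserve $Y$. Lemma~\ref{allK} now applies to every primitive $\lambda_0\in M\cap C$, and the Lie algebras of the corresponding groups $K$ generate $\mathfrak{so}(V)$. So $\operatorname{Lie}\mathcal G$ maps onto $\mathfrak{so}(V)$, and the kernel is $E=0$. Thus $\operatorname{Lie}\mathcal G$ is the graph of a $1$-cocycle $\mathfrak{so}(V)\to V$. As $n\geq3$, the algebra $\mathfrak{so}(V)$ is semisimple, and the cocycle is a coboundary by Whitehead's lemma. In other words there is an $a\in V$ such that $Y-a$ is invariant under $\SO^+(V)$.

At a smooth point $z$ of $Y-a$ the tangent space is a complex hyperplane containing $\mathfrak{so}(V)z$, so it is $z^\perp$. Hence $z^2$ is constant on $Y-a$, and $Y=Q(a,\kappa)$ for some $\kappa$.

It remains to see that $a$ is rational. The function $\Psi$ is invariant under $\Gamma$, and $\gamma Y=Y+(\gamma a-a)$. So $\gamma a-a\in\Sigma$ for all $\gamma\in\Gamma$. As $\Sigma/M^\vee$ is finite, we have $(\gamma-1)a\in M^\vee$ for all $\gamma$ in a subgroup of finite index. This subgroup fixes no nonzero vector, so $a$ is the unique solution of a system of rational linear equations.
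\end{proof}

Condition (R4) rules out the second case of the proposition.

\begin{Lemma}\label{nohyp}
Let $\Phi=\sum a(\mu)e^\mu$ be nonzero and absolutely convergent on $T$, with exponents $\mu\in\overline C$ all of the same norm. Then $\Phi$ does not vanish identically on the intersection of $T$ with a hyperplane $(\lambda_0,z)=x$, where $\lambda_0\in C$, if this intersection is nonempty.
\end{Lemma}

\begin{proof}
If $z_0$ lies on the hyperplane, so does $z_0+t$ for real $t\perp\lambda_0$. Vectors of $\overline C$ with the same norm have distinct projections to $\lambda_0^\perp$. So the terms of $\Phi(z_0+t)$ are distinct characters of $t$, and their sum is not zero.
\end{proof}

\section{Replicability and automorphic forms}\label{sec:aut}

Give $\widetilde V=V\oplus\R^2$ the form $(x,s,t)^2=x^2+2st$, of signature $(2,n)$, and put $\widetilde M=M\oplus\Z^2$. The map $Z(z)=(z,1,-z^2/2)$ identifies $T$ with the Hermitian symmetric domain of $\widetilde V$. A subgroup $\Or^+(\widetilde V)$ of index two in the orthogonal group acts on $T$ by $gZ(z)=j(g,z)Z(gz)$.

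For $k\in\frac12\Z$, a holomorphic function $\Phi$ on $T$ is a \emph{modular form of weight $k$} if
\begin{gather}\label{modular}
\Phi(gz)^2=j(g,z)^{2k}\Phi(z)^2
\end{gather}
for all $g$ in a subgroup of finite index in $\Or^+(\widetilde M)$. By the Koecher principle no condition at the cusps is needed. The least weight of a nonconstant form is the \emph{singular weight} $n/2-1$.

A vector $r\in\widetilde V$ with $r^2<0$ defines a reflection $\sigma_r\in\Or^+(\widetilde V)$ and a hypersurface $(Z(z),r)=0$. If $r$ is rational, the hypersurface is called a \emph{rational quadratic divisor}. The vector $(\lambda,0,-x)$ gives the hyperplane $(\lambda,z)=x$. The vector $r=(a,1,(\kappa-a^2)/2)$, of norm $\kappa<0$, gives $Q(a,\kappa)$, and in this case
\begin{gather}\label{inversion}
\sigma_rz=a+\frac{\kappa(z-a)}{(z-a)^2},\qquad j(\sigma_r,z)=\frac{(z-a)^2}{\kappa}.
\end{gather}

\begin{Theorem}\label{automorphy}
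Let $\Phi$ be a nontrivial replicable product of rank $n\geq3$ with $\rho^2=0$. Then $\Phi$ converges on $T$ to a modular form of singular weight $n/2-1$, and its zero set is a union of rational quadratic divisors.
\end{Theorem}

Let $\Phi=\Phi_0\Psi$ as in Lemma~\ref{factor}. By Proposition~\ref{zeros} and Lemma~\ref{nohyp}, the zero set of $\Psi$ is a union of quadrics $Q(a,\kappa)$ with $a\in V_\Q$. We first show that there is at least one.

\begin{Lemma}\label{exists}
The function $\Psi$ has a zero in $T$.
\end{Lemma}

\begin{proof}
Choose $\delta$ as in Lemma~\ref{conv}, and an isotropic $\delta'\in V_\Q$ with $(\delta,\delta')=1$. Let $V_0$ be the orthogonal complement of $\delta$ and $\delta'$. It has dimension $b=n-2\geq1$, and we write $v\cdot w=-(v,w)$ for its Euclidean inner product. Use coordinates $z=\tau\delta'+\omega\delta+w$ and $\mu=\ell\delta'+m\delta+v$, and call $\ell$ the \emph{level} of $\mu$. Then $\mu^2=2\ell m-|v|^2$, and
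\begin{gather}\label{FJ}
\Phi=\varphi(\tau)+\sum_{\ell>0}\theta_\ell(\tau,w)\ee(\ell\omega),\qquad
\theta_\ell=\sum_va(\ell,v)\,\ee\left(\frac{|v|^2\tau}{2\ell}-v\cdot w\right).
\end{gather}
Here $\varphi$ is the function \eqref{phi}, the vectors $v$ lie in a lattice, and $\ell\in D^{-1}\Z$ for some $D$. The support is $\Gamma$-stable, so some $\theta_\ell$ is nonzero. Let $\ell_1$ be the least such level. Below, the letters $c_i$ denote positive constants independent of $\ell$ and $\epsilon$.

The unipotent elements of $\Gamma$ which fix $\delta$ replace $v$ by $v+\ell x$, where $x$ runs through a lattice in $V_0$. They preserve $|a(\ell,v)|$. So each exponent of level $\ell$ is equivalent to one with $(\mu,y_0)=O(\ell)$, and convergence at $iy_0$ gives $|a(\ell,v)|\leq\exp(c_1\ell)$.

Let $w$ be real and $\im\tau=\epsilon\leq1$. Then $|\theta_\ell|\leq c_2\exp(c_1\ell)(\ell/\epsilon)^{b/2}$. Consequently, if $c_3$ is large,
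\begin{gather}\label{upper}
|\Phi-\varphi|\leq c_4\epsilon^{-b/2}\qquad\text{for}\ \im\omega\geq c_3.
\end{gather}
We may also take $c_3$ so large that $\Phi_0$ does not vanish at these points. Indeed, by Lemma~\ref{conv} a spacelike $\lambda$ with $R_\lambda\neq1$ has nonzero level $\ell$, which we may take to be positive by changing the sign of $\lambda$. Then $2\ell m\geq-B$, and so $\im(\lambda,z)=\ell\im\omega+m\epsilon\geq\ell c_3-B/(2\ell)>0$.

We now choose $\tau$ and $w$. By (R3), $\log|R_\delta|$ has mean zero on circles about the origin. So there is a $\tau$ with $\im\tau=\epsilon$ and $0<|\varphi(\tau)|\leq1$. By Parseval's identity and the periodicity of $|a(\ell_1,v)|$, the mean of $|\theta_{\ell_1}(\tau,w)|^2$ over real $w$ is at least $c_5^2\epsilon^{-b/2}$. So there is a real $w$ with $|\theta_{\ell_1}(\tau,w)|\geq c_5\epsilon^{-b/4}$. Put $X=\epsilon^{-b/4}/|\varphi(\tau)|$.

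Suppose that $\Psi$ has no zeros. Regard $\Phi/\varphi$ as a function of $\xi=\ee(\omega/D)$ on the fixed disc $|\xi|\leq\exp(-2\pi c_3/D)$. It is holomorphic, has no zeros, and equals $1$ at the centre. By \eqref{upper} its modulus is at most $1+c_4X^2$. Its logarithm begins with the term $(\theta_{\ell_1}/\varphi)\xi^{D\ell_1}$. The Borel--Carath\'eodory inequality for Taylor coefficients now gives
\begin{gather*}
c_5X\leq|\theta_{\ell_1}/\varphi|\leq c_6\log\big(1+c_4X^2\big).
\end{gather*}
Since $X\geq\epsilon^{-b/4}$, this is false for small $\epsilon$.
\end{proof}

\begin{Lemma}\label{reflect}
If $Q(a,\kappa)$ is a component of the zero set of $\Psi$, then $\kappa$ is a negative rational number, and the reflection \eqref{inversion} satisfies
\begin{gather}\label{anti}
\Phi(\sigma_rz)=-j(\sigma_r,z)^{n/2-1}\Phi(z).
\end{gather}
\end{Lemma}

\begin{proof}
Put $G(z)=\Phi(a+z)$. All exponents are isotropic or zero, so $G$ is annihilated by the wave operator $\Box$ of the form on $V$. Near any point of $Q(0,\kappa)$ the Kelvin transform
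\begin{gather*}
G^*(z)=\big(z^2/\kappa\big)^{1-n/2}\,G\big(\kappa z/z^2\big)
\end{gather*}
is defined, using the branch equal to $1$ on the quadric, and $\Box G^*=0$. For $z\in Q(0,\kappa)$ we have $(G+G^*)(sz)=G(sz)+s^{2-n}G(z/s)$. Since $G(z)=0$, this vanishes to second order at $s=1$. The quadric is not characteristic, because $\kappa\neq0$. By uniqueness in the Cauchy--Kovalevskaya theorem, $G=-G^*$ near the quadric.

Choose a rational $y\in C$ such that $f(s)=G(sy)$ is not identically zero on the upper half-plane $\Hh$. The function $f$ has a real period. Since $\kappa\notin[0,\infty)$, there is an $s_0\in\Hh$ with $s_0^2y^2=\kappa$. Near $s_0$ we have
\begin{gather}\label{oneline}
f(s)=-(s/s_0)^{2-n}f\big(s_0^2/s\big).
\end{gather}
The right side is holomorphic on the half-plane $\Hh'=\{s\mid s_0^2/s\in\Hh\}$, which contains $s_0$. So $f$ extends to $\Hh\cup\Hh'$.

If $\kappa$ is not real, the boundary of $\Hh'$ is not horizontal, and by periodicity $f$ extends to an entire function. Then \eqref{oneline} holds for all $s\neq0$. As $n\geq3$, it shows that $f(s)\to0$ when $|s|\to\infty$. So $f=0$, a contradiction. Hence $\kappa<0$, and \eqref{anti} holds on all of $T$ by analytic continuation.

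In particular $\sigma_r$ preserves the zero set of $\Phi$. Take $t\in M^\vee$ with $t^2\neq0,\kappa$. Then $\Phi$ vanishes on $Q(a+t,\kappa)$, and a direct calculation shows that the image of this quadric under $\sigma_r$ is a quadric with centre $a+\kappa t/(t^2-\kappa)$. It is not a hyperplane, so it is a component of the zero set of $\Psi$. Its centre is therefore rational, and $\kappa\in\Q$.
\end{proof}

To pass from one reflection to an arithmetic group we use a theorem of Raghunathan \cite{Rag} and Venkataramana \cite{Ven}, in the form given in \cite[Proposition~4.10]{BM}. \emph{Let $\mathbf G$ be a $\Q$-simple group of real rank at least two, and let $U$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. Then any subgroups of finite index in $U(\Z)$ and $U^-(\Z)$ together generate a subgroup of finite index in $\mathbf G(\Z)$.}

\begin{proof}[Proof of Theorem~\ref{automorphy}]
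The group $\SO(\widetilde V)$ is absolutely almost simple and has real rank two. Let $U$ be the unipotent radical of the stabilizer of the isotropic line through $\varepsilon=(0,0,1)$. It acts on $T$ by real translations, with $j=1$. Since $\rho$ is rational, $\Phi$ is invariant under a subgroup of finite index in $U(\Z)$.

By Lemmas~\ref{exists} and~\ref{reflect} there is a rational reflection $\sigma_r$ satisfying \eqref{anti}, with $(r,\varepsilon)=1$. We have $(\sigma_r\varepsilon,\varepsilon)=-2/\kappa\neq0$, so $U^-=\sigma_rU\sigma_r$ is opposite to $U$. The elements $g$ which satisfy \eqref{modular} with $k=n/2-1$ form a group. This group contains $\sigma_r$, and so it contains subgroups of finite index in both $U(\Z)$ and $U^-(\Z)$. By the theorem just quoted it contains a subgroup of finite index in $\Or^+(\widetilde M)$.

The zeros of $\Phi_0$ lie on rational quadratic divisors by Lemma~\ref{factor}, and those of $\Psi$ do so by Lemma~\ref{reflect}.
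\end{proof}

Wang and Williams \cite[Theorems~1.2 and~1.5]{WW} proved the following for a nonconstant modular form of singular weight on $\Or(2,n)$, $n\geq3$, whose zero set is a union of rational quadratic divisors. Its zeros are simple, and either $n\leq20$, or $n=26$ and the form is a constant multiple of $\Phi_{12}$. Their theorem can now be applied to formal products.

\begin{Corollary}\label{rank}
A nontrivial replicable product with $\rho^2=0$ has rank at most $20$, or else it has rank $26$ and is a constant multiple of an expansion of $\Phi_{12}$ at a cusp.
\end{Corollary}

\begin{Remark}
Once $\Phi$ is known to be modular, \eqref{FJ} is its Fourier--Jacobi expansion. So $\varphi$ is a modular form of weight $n/2-1$ without zeros in $\Hh$, and the coefficients of $\log(\Phi/\varphi)$ as a series in $\ee(\omega/D)$ are weakly holomorphic Jacobi forms of weight $0$. In this sense the modularity of the exponents of the product is a conclusion of the theorem.
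\end{Remark}

\section{Generalized Kac--Moody algebras and replication}\label{sec:lie}

Let $(\alpha_i)$ be a family of positive vectors which generate $M$. Repetitions are allowed, but we require that only finitely many $i$ have $(\alpha_i,y_0)$ below any given bound. Suppose that $(\alpha_i,\alpha_j)\geq0$ for $i\neq j$, and that $2(\alpha_i,\alpha_j)/\alpha_i^2\in\Z$ when $\alpha_i^2<0$. We call the $M$-graded generalized Kac--Moody algebra $\g$ with these simple roots \emph{Lorentzian}. No automorphy is included in this term. For $\alpha\neq0$ we write $\mult(\alpha)=\dim\g_\alpha$.

The spacelike simple roots are called real and the others imaginary. The reflections in the real simple roots generate the Weyl group $W$, and every spacelike root is conjugate under $W$ to a real simple root. If $\alpha$ is a real simple root then $2\alpha/\alpha^2\in M^\vee$, so $4/\alpha^2$ is a nonzero norm of $M^\vee$. The norms of the spacelike roots are therefore bounded.

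A \emph{Weyl vector} is a $\rho\in V$ with $(\rho,\alpha_i)=-\alpha_i^2/2$ for all simple roots, real and imaginary. When there is one, the denominator identity \cite{B88} reads
\begin{gather}\label{denom}
\Phi=e^\rho\prod_{\alpha>0}\big(1-e^\alpha\big)^{\mult(\alpha)}=\sum_{w\in W}\det(w)\sum_I(-1)^{|I|}e^{w(\rho+\alpha_I)}.
\end{gather}
Here $I$ runs over the finite sets of indices of pairwise orthogonal imaginary simple roots, and $\alpha_I=\sum_{i\in I}\alpha_i$. Since $(\rho+\alpha_I)^2=\rho^2$, the function $\Phi$ satisfies (R4).

We call a function on a subset of $M$ \emph{arithmetic} if, for some $N$, its value at $\alpha$ depends only on $\alpha^2$ and the class of $\alpha$ in $M/NM$. Our main theorem is the following.

\begin{Theorem}\label{main}
Let $\g$ be a Lorentzian generalized Kac--Moody algebra of rank $n\geq3$ with a Weyl vector $\rho$. Suppose that the function $\mult$ is arithmetic on $M\setminus\{0\}$. Then:
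\begin{enumerate}\itemsep=0pt
\item[$1)$] $\rho^2=0$;
\item[$2)$] the denominator function $\Phi$ is a holomorphic modular form of singular weight $n/2-1$ on $\Or(2,n)$, and its zero set is a union of rational quadratic divisors;
\item[$3)$] either $n\leq20$, or $n=26$ and, after rescaling the form, $\g$ has the simple roots of the fake monster Lie algebra.
\end{enumerate}
\end{Theorem}

What remains is chiefly to exclude a timelike Weyl vector. In that case $\Phi$ satisfies a Klein--Gordon equation, and the Kelvin transform is not available. We use the spectral theory of the Weyl chamber instead.

\begin{Proposition}\label{massive}
Let $\g$ be Lorentzian of rank $n\geq3$, with no imaginary simple roots and with a Weyl vector $\rho\in C$. Suppose that $W$ has finite index in the isometry group of $M$, and that the isotropic roots have bounded multiplicities. Then there is no arithmetic function $c$ on $M\cap C$ such that, for every $\eta>0$,
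\begin{gather*}
\mult(\alpha)-c(\alpha)=O\big(\exp\big(\eta\sqrt{\alpha^2}\big)\big),\qquad\alpha\in M\cap C.
\end{gather*}
\end{Proposition}

\begin{proof}
Suppose that $c$ exists. The series $\Phi=\sum\det(w)e^{w\rho}$ converges on $T$. The proof of Lemma~\ref{factor} applies and gives $\Phi=\Phi_0\Psi$, where $\Psi$ is holomorphic and $\Phi_0$ vanishes only on the hyperplanes $(\alpha,z)\in\Z$ with $\alpha$ a spacelike root.

Since $(\alpha,y)\geq\sqrt{\alpha^2y^2}$ for $\alpha,y\in C$, the product of the $(1-e^\alpha)^{\mult(\alpha)-c(\alpha)}$ over $M\cap C$ converges on $T$ and has no zeros. Dividing $\Psi$ by it gives a function to which Proposition~\ref{zeros} applies. With Lemma~\ref{nohyp} we conclude that the zero set of $\Psi$ is a union of quadrics $Q(a,\kappa)$ with $a$ real.

Let $H=\{y\in C\mid y^2=1\}$ be hyperbolic space, of dimension $n-1$. Let $P\subset H$ be the open Weyl chamber, which has finite volume and contains $\hat\rho=\rho/\sqrt{\rho^2}$. For $t>0$ and $y\in H$ put
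\begin{gather*}
u_t(y)=\Phi\bigg(\frac{ity}{2\pi\sqrt{\rho^2}}\bigg)=\sum_{w\in W}\det(w)\exp\big({-}t\cosh d(y,w\hat\rho)\big).
\end{gather*}
This is a bounded real function of $y$.

We claim that if $u_{t_0}$ is not identically zero, then it does not change sign on $P$. By continuity there is an open interval $I$ about $t_0$ on which no $u_t$ is identically zero. A point $iy$ lies on $Q(a,\kappa)$ exactly when $a^2-y^2=\re\kappa$ and $-2(a,y)=\im\kappa$. For $a=0$ the set of such $y$ is empty or a whole hyperboloid, and the latter would make some $u_t$ vanish. For $a\neq0$ it has codimension at least two in $C$. Moreover $\Phi_0(iy)\neq0$ when $y$ lies in the cone over $P$. So the zero set of $(t,y)\mapsto u_t(y)$ in $I\times P$ is a locally finite union of sets of codimension at least two. Its complement is connected, which proves the claim.

The Laplacian on $P$ with Dirichlet boundary conditions has discrete spectrum, because each cusp of $P$ has a compact cross-section with nonempty boundary. Let $f_1,f_2,\dots$ be an orthonormal basis of eigenfunctions, with increasing eigenvalues $(n-2)^2/4+\nu_j^2$. The least eigenvalue is simple, and we may take $f_1>0$ on $P$. It is strictly greater than $(n-2)^2/4$, which is the bottom of the spectrum of $H$ and is not an eigenvalue there. So we may take $0<\nu_1<\nu_2\leq\cdots$.

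Each $f_j$ extends by $f_j(wy)=\det(w)f_j(y)$ to a bounded eigenfunction on $H$. Unfolding and applying the Selberg transform gives
\begin{gather}\label{selberg}
\int_Pu_tf_j=\int_H\exp\big({-}t\cosh d(y,\hat\rho)\big)f_j(y)\,dy=2\left(\frac{2\pi}{t}\right)^{n/2-1}K_{i\nu_j}(t)\,f_j(\hat\rho),
\end{gather}
where $K_{i\nu}$ is the modified Bessel function. If $K_{i\nu_1}(t)=0$, then $u_t$ is orthogonal to the positive function $f_1$. By the claim, $u_t$ is then identically zero.

There is a $j>1$ with $f_j(\hat\rho)\neq0$. Otherwise \eqref{selberg} would make every $u_t$ a multiple of $f_1$, whereas $u_t(y)/u_t(\hat\rho)\to0$ as $t\to\infty$ for $y\in P\setminus\{\hat\rho\}$. Put $\nu=\nu_1$ and $\nu'=\nu_j>\nu$. By \eqref{selberg}, every positive zero of $K_{i\nu}$ is a zero of $K_{i\nu'}$. We show that this is impossible.

For real $t$ we have $K_{i\nu}(t)=-\pi\im I_{i\nu}(t)/\sinh\pi\nu$, and
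\begin{gather*}
I_{i\nu}(t)=\frac{(t/2)^{i\nu}}{\Gamma(1+i\nu)}\left(1+\frac{t^2}{4(1+i\nu)}+O\big(t^4\big)\right).
\end{gather*}
So the small zeros of $K_{i\nu}$ are the points at which an increasing function
\begin{gather*}
F_\nu(t)=\log\frac t2-\frac{t^2}{4(1+\nu^2)}+O\big(t^4\big)
\end{gather*}
takes values in a certain coset of $(\pi/\nu)\Z$. The same holds for $\nu'$. List the small zeros of $K_{i\nu}$ as $t_1>t_2>\cdots$, so that $t_k\to0$ and $F_\nu(t_{k+1})=F_\nu(t_k)-\pi/\nu$. Put
\begin{gather*}
d_k=F_{\nu'}(t_k)-F_\nu(t_k)=\frac{t_k^2}{4}\left(\frac1{1+\nu^2}-\frac1{1+\nu'^2}\right)+O\big(t_k^4\big).
\end{gather*}
Then $d_k\to0$, and $d_k\neq0$ for large $k$. But $d_{k+1}-d_k$ lies in the closed discrete set $\pi/\nu+(\pi/\nu')\Z$ and tends to $0$. So $d_k$ is eventually constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For primitive $\lambda$ put $R_\lambda(X)=\prod_{k\geq1}(1-X^k)^{\mult(k\lambda)}$. Condition (R1) holds by hypothesis. Condition (R2) holds because the spacelike roots have bounded norms and $\mult(-\alpha)=\mult(\alpha)$. The isotropic multiplicities take only finitely many values, which gives (R3). So $\Phi$ is a nontrivial replicable product, and $\rho\in\overline C$ by Lemma~\ref{equiv}.

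Suppose that $\rho^2>0$. An imaginary simple root $\alpha$ lies in $\overline C$, so it would satisfy $0<(\rho,\alpha)=-\alpha^2/2\leq0$. Hence there are none, and the support of $\Phi$ is $W\rho$. By Lemma~\ref{equiv}, $\Gamma\rho\subset W\rho$. The stabilizer of $\rho$ in the isometry group of $M$ is finite, so $W$ has finite index in that group. This contradicts Proposition~\ref{massive} and proves~1). Part~2) is now Theorem~\ref{automorphy}.

By Corollary~\ref{rank} it remains to consider the case where $\Phi$ is an expansion of $\Phi_{12}$. All the zero-dimensional cusps of $II_{2,26}$ are equivalent. So up to a constant, a rational similitude and a rational translation of $z$, the function $\Phi$ is \eqref{fake}. After rescaling the form, this means that
\begin{gather*}
\prod_{\alpha\in M,\ \alpha>0}\big(1-e^\alpha\big)^{\mult(\alpha)}=\prod_{\alpha\in\Lambda,\ \alpha>0}\big(1-\chi(\alpha)e^\alpha\big)^{p_{24}(1+\alpha^2/2)},
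\end{gather*}
where $\Lambda\subset V_\Q$ is a copy of $II_{1,25}$ and $\chi$ is a character of $\Lambda$. The factors belonging to each ray must agree. On the ray through a positive $\alpha\in\Lambda$ of norm $-2$, the right side contributes $1-\chi(\alpha)e^\alpha$. The left side contributes a finite product of terms $1-e^\beta$, so the sum of its coefficients is zero. Hence $\chi(\alpha)=1$. These vectors generate $\Lambda$, so $\chi=1$. Thus $\g$ has the root multiplicities of the fake monster Lie algebra, and by \eqref{denom} it has the same simple roots.
\end{proof}

For $E_{10}$ it is known from the calculations of Kac, Moody and Wakimoto \cite{KMW} that the norm alone does not determine the multiplicity. Proposition~\ref{massive} shows that congruence conditions cannot repair this, for any hyperbolic algebra of rank at least three.

\begin{Corollary}
Let $\g$ be a symmetrizable Kac--Moody algebra of hyperbolic type and of rank at least $3$. Then $\mult$ is not arithmetic on the timelike vectors of the root lattice, even up to an error $\exp\big(o\big(\sqrt{\alpha^2}\big)\big)$.
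\end{Corollary}

\begin{proof}
The Weyl chamber is a simplex of finite volume with $\rho$ in the interior of its cone. So $\rho\in C$, and $W$ has finite index in the isometry group of $M$. Every isotropic root is conjugate to a root of one of finitely many affine subalgebras \cite[Chapter~5]{Kac}, so these roots have bounded multiplicities. Now apply Proposition~\ref{massive}.
\end{proof}

\section{Comments and questions}

Our theorems concern rank at least three, and say nothing about Norton's original question in rank two. The restriction enters at several points. We used the semisimplicity of $\mathfrak{so}(V)$ in Proposition~\ref{zeros}, the growth of theta functions in Lemma~\ref{exists}, and the positivity of the singular weight in Lemma~\ref{reflect}. The last two explain why exceptional solutions such as $q^{-1}+a_1q$ disappear in higher rank.

Some hypothesis like the existence of a Weyl vector is needed if the multiplicities are to be modular. The Lie algebra of physical states of $II_{1,9}$ has multiplicities which depend only on the norm \cite{BGN}, but their generating function $q^{-1}(1-q)\prod_k(1-q^k)^{-9}$ is not a modular form.

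Cummins and Matias \cite{CM} found irrational coefficients to be an obstacle to extending $(2+)$-replication. They cause no difficulty in Theorem~\ref{automorphy}, since Lemma~\ref{hecke} uses only correspondences congruent to the identity modulo $N$. The price is that the argument does not recover the power maps of a group acting on the Lie algebra. It would be interesting to know what the remaining correspondences say about them.

Three questions are left open. First, can (R3) be deduced from the other conditions? It is automatic for the Lie algebras of Theorem~\ref{main}, but we have not proved it in general. Second, is there a nontrivial replicable product with $\rho^2>0$? We have excluded this only for Lie algebras, where $\Phi$ is real on $iC$. Third, is every replicable product with $\rho^2=0$ a Borcherds lift? By Theorem~\ref{automorphy} and Bruinier's converse theorem \cite{Bru}, this is so if $\Phi$ is modular for the discriminant kernel of an even lattice which splits off $II_{1,1}\oplus II_{1,1}(m)$. We have not shown that such a lattice always exists.

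\end{document}
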